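\documentclass[10pt,a4paper,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\im}{\mathrm i}\newcommand{\di}{\mathrm d}
\newcommand{\pa}{\partial}\newcommand{\vf}{\varphi}\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\od}{\omega\cdot\partial_\varphi}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}
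\newcommand{\cU}{\mathcal U}\newcommand{\cW}{\mathcal W}\newcommand{\cH}{\mathcal H}
\newcommand{\sm}{\mathsf m}\newcommand{\sk}{\mathsf k}\newcommand{\sfc}{\mathsf c}
\newcommand{\bc}{\mathbf c}\newcommand{\fr}{\mathfrak r}\newcommand{\fK}{\mathfrak K}
\newcommand{\tB}{\mathtt B}\newcommand{\tV}{\mathtt V}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\diag}{diag}

\title{\bf Traveling almost-periodic water waves\\ with constant vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract.}
We construct time {\it almost-periodic} traveling waves, with infinitely many rationally independent frequencies, for the space periodic gravity-capillary water waves equations with constant vorticity. They exist for every depth, gravity and vorticity and for {\it every} positive surface tension, and so do quasi-periodic waves with any finite number of frequencies. For almost every surface tension, solutions of both kinds bifurcate from an {\it arbitrary} finite superposition of linear waves, counter-propagating waves of equal wavelength included.

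\tableofcontents

\section{Introduction and main results}

Space periodic water waves do not disperse, and the known global solutions are recurrent: they are steady, time periodic or time quasi-periodic. Quasi-periodic traveling waves of a gravity-capillary fluid with constant vorticity were constructed by Berti, Franzoi and Maspero \cite{BFM}. Their theorem has three restrictions. The number of frequencies is finite, although a general linear wave has infinitely many. The surface tension lies in a Cantor set which depends on the amplitudes, so that nothing is asserted about a given fluid. Finally, the excited waves must have distinct wavelengths.

Theorem \ref{thm:A} below removes the first two restrictions, for suitably chosen wave numbers. Theorem \ref{thm:B} removes the first and the third, for arbitrary leading wave numbers and almost every surface tension.

\paragraph{The water waves equations.}
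A perfect fluid with constant vorticity $\gamma$ occupies the region $-h<y<\eta(t,x)$, where $x\in\T:=\R/2\pi\Z$ and $h\in(0,+\infty]$. Let $\psi$ be the trace on the surface of the potential of the irrotational part of the velocity, and let $G(\eta)$ be the Dirichlet--Neumann operator. With gravity $g\geq0$ and surface tension $\kappa>0$, the unknown $u=(\eta,\psi)$ solves (see \cite{Wa,BFM})
\begin{equation}\label{ww}
\begin{cases}
\eta_t=G(\eta)\psi+\gamma\eta\eta_x\\[1mm]
\psi_t=-g\eta-\dfrac{\psi_x^2}2+\dfrac{(\eta_x\psi_x+G(\eta)\psi)^2}{2(1+\eta_x^2)}
+\kappa\Big(\dfrac{\eta_x}{\sqrt{1+\eta_x^2}}\Big)_x+\gamma\eta\psi_x+\gamma\pa_x^{-1}G(\eta)\psi\,.
\end{cases}
\end{equation}
We write \eqref{ww} as $u_t=X(u)$. The function $\eta$ has zero average and $\psi$ is taken modulo constants, so that wave numbers range over $\Z_*:=\Z\setminus\{0\}$.

\paragraph{Linear water waves.}
Put $G_j:=j\tanh(hj)$, where $\tanh(hj)$ means $\operatorname{sign}j$ if $h=+\infty$. The linear frequency $\Omega_j$ is the positive root of
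\begin{equation}\label{disp}
\Omega_j^2/G_j-\gamma\,\Omega_j/j=g+\kappa j^2\,.
\end{equation}
For a finite set $S\subset\Z_*$ and amplitudes $a\in(0,\infty)^S$, the function
\[
u^{\rm lin}_a(\vf,x):=\sum_{j\in S}a_j\big(\cos(jx-\vf_j),\ \Omega_jG_j^{-1}\sin(jx-\vf_j)\big),
\]
evaluated at $\vf_j=\Omega_jt$, solves the equations linearized at $u=0$.

\paragraph{Main results.}
\begin{defn}\label{def:TW}{\bf (Traveling wave with $\nu$ frequencies)}
Let $S\subset\Z_*$ have cardinality $\nu\in\N\cup\{\infty\}$. A solution of \eqref{ww} is a {\it traveling wave with $\nu$ frequencies} and sites $S$ if
\[
u(t,x)=U\big((\omega_jt-jx)_{j\in S}\big),
\]
where the map $\vf\mapsto U((\vf_j-jx)_{j\in S})$ is continuous from $\T^S$ to $C^\infty(\T,\R^2)$, the $\omega_j$ are rationally independent, and the Fourier support of $U$ generates the whole dual group of $\T^S$.
\end{defn}

The frequency module of such a solution has rank $\nu$. If $\nu=\infty$ the solution is therefore almost-periodic in time, with values in every Sobolev space, and it is not quasi-periodic.

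\begin{thm}\label{thm:A}{\bf (Almost-periodic waves for every surface tension)}
Let $\kappa>0$, $g\geq0$, $h\in(0,+\infty]$ and $\gamma\in\R$. For every sufficiently large integer $j_0$ and every $\nu\in\N\cup\{\infty\}$, the equations \eqref{ww} have traveling waves with $\nu$ frequencies and space period $2\pi/j_0$, arbitrarily small in any given Sobolev norm. If $\nu<\infty$, then $U$ is $C^\infty$, $\omega$ is Diophantine, and the waves are linearly stable under perturbations with the same space period.
\end{thm}

\begin{thm}\label{thm:B}{\bf (Bifurcation from an arbitrary linear wave)}
Let $g>0$, $h\in(0,+\infty]$ and $\gamma\in\R$. For almost every $\kappa>0$ the following holds. Let $S\subset\Z_*$ be any finite non-empty set and let $|S|\leq\nu\leq\infty$. For every small $a\in(0,\infty)^S$ there is a traveling wave $u$ with $\nu$ frequencies, whose sites contain $S$, such that, as $a\to0$,
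\[
\omega_j\to\Omega_j\quad(j\in S),\qquad
\sup_{t\in\R}\|u(t,\cdot)-u^{\rm lin}_a(\omega t,\cdot)\|_{H^s}=o(|a|)\quad\text{for every }s\,.
\]
If $\nu<\infty$, then $U$ is $C^\infty$, the remainder is $o(|a|)$ in every $H^s(\T^\nu)$, $\omega$ is Diophantine, and the wave is linearly stable.
\end{thm}

As in \cite{BFM}, linear stability means that the linearized equation is reducible to constant coefficients, with a diagonal and purely imaginary part in the directions normal to the torus. We add some comments.

1) {\sc Comparison with \cite{BFM}.} The main theorem of \cite{BFM} treats the case $\nu=|S|$, $S\cap(-S)=\emptyset$ of Theorem \ref{thm:B}, for $\kappa$ in a set which depends on $a$ and has asymptotically full measure. When $S$ contains opposite sites, some combinations of linear frequencies may vanish for all $\kappa$, and this case is left open there. For $\gamma=0$ and $S=\{j,-j\}$ we obtain traveling-standing waves of the kind computed numerically by Wilkening \cite{Wi}.

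2) In Theorem \ref{thm:B} the smallness of $a$ depends on $\kappa$. The solutions form Cantor families, and the remainder absorbs a small adjustment of the amplitudes. Some values of $\kappa$ have to be excluded once $S$ is prescribed: at a Wilton resonance $\Omega_2=2\Omega_1$ of an irrotational fluid, the first harmonic of a steady wave forces a second harmonic of comparable size.

3) The sites which we add to $S$ are very sparse and their amplitudes decay very fast. We do not obtain tori on which all the modes are excited, we do not claim stability for $\nu=\infty$, and we do not treat $\kappa=0$.

4) {\sc Ideas of the proof.} We add one frequency at a time. The normal frequencies of a quasi-periodic wave have the form
\[
\mu_j=m_{3/2}|j|^{3/2}+m_1j+m_{1/2}|j|^{1/2}+O(1).
\]
The property which we propagate is that {\it the tangential frequencies and $m_{3/2},m_1,m_{1/2}$ are linearly independent functions of the parameters}. It splits a resonance involving a high site $J$ into three arithmetic relations, which leave only trivial possibilities (Lemma \ref{lem:nonres}). It is inherited by the new torus because a short ripple interacts with itself as a pure capillary wave does, and the relevant constant is $1/16\neq0$ (Lemma \ref{lem:self}). At every stage we construct a solution in formal power series. Hence we only need a Nash--Moser theorem with arbitrary polynomial losses, and this has a short proof.

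\paragraph{Literature.}
The closest results fall into three groups. A wider survey is \cite{Be}.

($i$) {\it Steady and standing waves.} Steady waves with constant vorticity, including the resonant ones, are studied in \cite{BBMM}. We shall use the explicit capillary waves of Crapper \cite{Cr}. Time periodic standing waves were constructed in \cite{IPT,AB}, and quasi-periodic ones in \cite{BM,BBHM}.

($ii$) {\it Quasi-periodic traveling waves.} Besides \cite{BFM}, these are known for pure gravity fluids, by Feola--Giuliani \cite{FG}, Berti--Franzoi--Maspero \cite{BFM2} and, in three dimensions, Feola--Montalto--Terracina \cite{FMT}. The resonances between opposite sites also appear in the normal form of Berti--Maspero--Murgante \cite{BMM}. We know of no earlier construction of almost-periodic water waves.

($iii$) {\it Infinite dimensional tori.} The first results, by Bourgain \cite{Bo} and P\"oschel \cite{Po}, use infinitely many external parameters. The scheme of adding one frequency at a time is P\"oschel's; see also Berti--Biasco \cite{BB}. Equations without external parameters were treated by Bernier--Gr\'ebert--Robert \cite{BGR} and Bernier--Procesi \cite{BP} (Schr\"odinger), Wu--Yuan \cite{WY} (modified KdV) and Huang \cite{Hu} (Benjamin--Ono). In \cite{Hu} too, the new site is taken very high and its frequency shift is computed on the previous torus. In all these equations the nonlinearity has lower order than the linear part. A forced quasi-linear equation is considered in \cite{CMP}.

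Steps 1 and 3 of Section \ref{sec:red} are taken from \cite{AB,BM,BFM}. The notion of non-degeneracy is R\"ussmann's \cite{Ru}, brought to PDEs in \cite{BaBM}. Its use for formal series at a Diophantine torus is in the spirit of Eliasson--Fayad--Krikorian \cite{EFK}, and the use of reversibility goes back to Moser \cite{Mo}.

\section{Hamiltonian structure and linearization at the origin}\label{sec:ham}

By \cite{Wa}, the system \eqref{ww} is Hamiltonian, with symplectic form and Hamiltonian
\begin{gather}
\cW(u_1,u_2)=\int_\T(\eta_1\psi_2-\psi_1\eta_2-\gamma\eta_1\pa_x^{-1}\eta_2)\,\di x,\notag\\
H=\int_\T\Big(\frac12\psi G(\eta)\psi+\frac g2\eta^2+\kappa\sqrt{1+\eta_x^2}-\frac\gamma2\psi_x\eta^2+\frac{\gamma^2}6\eta^3\Big)\di x\,.\label{ham}
\end{gather}
It is translation invariant, and it is reversible for the involution $\mathcal S(\eta,\psi)(x)=(\eta(-x),-\psi(-x))$. The reflection $x\mapsto-x$ changes $(j,\gamma)$ into $(-j,-\gamma)$. We shall use the shape derivative formula \cite{La}
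\begin{equation}\label{shape}
\di G(\eta)[\hat\eta]\psi=-G(\eta)(\tB\hat\eta)-\pa_x(\tV\hat\eta),\qquad
\tB:=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\quad \tV:=\psi_x-\tB\eta_x\,.
\end{equation}

Let $e_{j,+}:=(e^{\im jx},0)$ and $e_{j,-}:=(0,e^{-\im jx})$. Define the Fourier multiplier $\cM$ by
\[
\cM e_{j,+}:=\tfrac12(1,-\im\Omega_j/G_j)e^{\im jx},\qquad \cM e_{j,-}:=\overline{\cM e_{j,+}}\,.
\]
Then $\cM^{-1}\di X(0)\cM e_{j,\sigma}=-\im\sigma\Omega_je_{j,\sigma}$. With $D:=-\im\pa_x$ we put
\[
\Lambda_1:=D,\qquad \Lambda_r:=\diag(|D|^r,-|D|^r)\quad\text{for }r=\tfrac12,\tfrac32\,.
\]
Sums over $r$ always run over $\{\frac12,1,\frac32\}$.

\paragraph{Labels and divisors.}
Fix a finite set $S\subset\Z_*$, and let $\nu:=|S|$, $\vec\jmath:=(j)_{j\in S}$ and $\vf\in\T^S$. A {\it label} is a finitely supported integer sequence $n=(n_j)_{j\in\Z_*}$. We denote by $\mathbf 1_j$ the unit labels and by $\ell(n)\in\Z^S$ the restriction of $n$ to $S$, and we set
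\begin{gather*}
\ord n:=\sum_{j\notin S}|n_j|,\qquad |n|_1:=\sum_j|n_j|,\qquad \|n\|:=1+|\bc(n)|,\\
\bc(n):=\Big(\ell(n),\ \sum_{j\notin S}n_j|j|^{3/2},\ \sum_{j\notin S}n_jj,\ \sum_{j\notin S}n_j|j|^{1/2}\Big).
\end{gather*}
The mode $e^{\im\ell\cdot\vf}e_{j,\sigma}$ has label $\ell+\sigma\mathbf 1_j$. The entry of an operator $A(\vf)$ which sends $e_{j',\sigma'}$ to this mode has label $\ell+\sigma\mathbf 1_j-\sigma'\mathbf 1_{j'}$. A function is {\it traveling}, that is a function of $\vf-\vec\jmath x$, exactly when all its labels have zero momentum $\sum jn_j$. Operators with this property are called {\it momentum preserving}.

A {\it divisor} is a label $n\neq0$ with zero momentum and $\ord n\leq2$. For a divisor,
\begin{equation}\label{weight}
\|n\|\leq C\Big(\la\ell(n)\ra+\Big|\sum_{j\notin S}n_j|j|^{3/2}\Big|\Big).
\end{equation}
The indices $j\notin S$ of a divisor with $\|n\|\leq L$ are $O(L^2)$. Hence there are $O(L^{\nu+4})$ such divisors.

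The modes of label $0$ are $E_{j,\sigma}:=e^{-\im\sigma\vf_j}e_{j,\sigma}$, $j\in S$. We call $\E$ their span and $\Pi_\E$ the orthogonal projector on it.

\paragraph{Symmetries.}
A function is reversible if $\mathcal Su(\vf)=u(-\vf)$, and anti-reversible if $\mathcal Su(\vf)=-u(-\vf)$. For a real function this means that its coefficients on the modes $e^{\im\ell\cdot\vf}\cM e_{j,\sigma}$ are real, respectively imaginary. We denote by $\E^+$ and $\E^-$ the corresponding $\nu$-dimensional real subspaces of $\E$.

Throughout, $u$ is real, reversible and traveling, and operators are real and momentum preserving. Changes of variables have real entries, while the linearized operators have imaginary entries. All the constructions below preserve these properties, and we do not repeat this each time.

\section{Functional setting}\label{sec:fun}

Our objects depend smoothly on $\vf$ and on a parameter $\lambda\in\R^d$, and $\pa^\alpha$ denotes a derivative in $(\vf,\lambda)$. They also depend on a number $N\geq2$. We use the following convention. Exponents $c$ are independent of $N$, of the order of the derivatives and of the Sobolev index. Constants $C$ are only independent of $N$. In each implication, the exponents of the conclusion are determined by those of the hypothesis, and each constant is determined by finitely many constants of the hypothesis.

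We write a momentum preserving operator as
\[
Ae^{\im jx}=\sum_\ell A_\ell(j)\,e^{\im\ell\cdot\vf}e^{\im(j-\vec\jmath\cdot\ell)x},\qquad
|A|_m:=\sum_\ell\sup_j\la j\ra^{-m}|A_\ell(j)|\,.
\]
Here $A_\ell(j)$ is a scalar or a $2\times2$ matrix, equal to zero if $j=0$ or $j=\vec\jmath\cdot\ell$. We denote by $\Delta$ the finite difference in $j$, and by $H^s_M$ the Sobolev space with norm $\|\la D/M\ra^sf\|_{L^2(\T)}$.

\begin{defn}{\bf (Moderate objects)}
A Banach space valued function is {\it moderate} if $\|\pa^\alpha f\|\leq CN^{c(1+|\alpha|)}$ for all $\alpha$. An operator $A$ is
\begin{itemize}
\item a {\it symbol of order $m$} if $|\pa^\alpha\Delta^kA|_{m-k}\leq CN^{c(1+|\alpha|+k)}$ for all $\alpha,k$;
\item {\it smoothing} if $|\pa^\alpha A|_{-k}\leq CN^{c(1+|\alpha|+k)}$ for all $\alpha,k$;
\item {\it tempered} if $\pa^\alpha A:H_M^{s+c(1+|\alpha|)}\to H^s_M$ has norm at most $CM^{c(1+|\alpha|)}$, for all $\alpha$, all $s\in\R$ and all $M\geq N^c$.
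\end{itemize}
\end{defn}

On traveling functions $\pa_x=-\vec\jmath\cdot\pa_\vf$, so that a moderate traveling function is a symbol of order $0$.

\begin{lem}\label{lem:calc}{\bf (Calculus)}
\begin{enumerate}
\item The product of symbols of orders $m$, $m'$ is a symbol of order $m+m'$. If they are scalar, their commutator has order $m+m'-1$.
\item Symbols and moderate $\cL(L^2)$-valued maps are tempered. Products of tempered operators are tempered, and they are smoothing if one factor is smoothing.
\item Let $A$ be a skew-symmetric scalar symbol of order $1/2$. Then $e^{tA}$, $|t|\leq1$, is tempered. If $Q$ is a scalar symbol of order $m$, then so is $e^{-tA}Qe^{tA}$, and it differs from the first $k$ terms of its Lie series by a symbol of order $m-k/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma^m_M$ be the class defined by
\[
|\pa_\lambda^\alpha\Delta^kA_\ell(j)|\leq CM^{|\alpha|}\la\ell/M\ra^{-k'}\la j/M\ra^{m-k}\qquad\text{for all }\alpha,k,k'.
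\]
An operator is a symbol of order $m$ if and only if, for some $c$, it lies in $M^c\Sigma_M^m$ for all $M\geq N^c$. We have $(AA')_\ell(j)=\sum_{\ell'}A_{\ell-\ell'}(j-\vec\jmath\cdot\ell')A'_{\ell'}(j)$, and a shift by $\vec\jmath\cdot\ell'$ changes a symbol by a sum of $|\vec\jmath\cdot\ell'|$ differences. By Peetre's inequality for $\la j/M\ra$,
\begin{equation}\label{sigma}
\Sigma_M^m\Sigma_M^{m'}\subset M^\nu\Sigma_M^{m+m'},\qquad
[\Sigma_M^m,\Sigma_M^{m'}]\subset M^{\nu+1}\Sigma_M^{m+m'-1},
\end{equation}
the latter for scalar symbols. This proves item 1. Expanding the shift once more gives the usual Poisson bracket as the leading term of a commutator.

The same inequality, which here uses only $k=0$, proves the first assertion of item 2. The others follow from Leibniz' rule, because $|A|_{-k}$ is bounded by the norms in $\cL(H^{-k},L^2)$ of $\nu+1$ derivatives of $A$ in $\vf$.

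For item 3, the operator $[\la D/M\ra^s,A]\la D/M\ra^{-s}$ has norm at most $CN^cM^{-1/2}$ on $L^2$. By the energy estimate, $e^{tA}$ is bounded on $H^s_M$, uniformly for $M\geq N^{2c}$. Duhamel's formula then shows that it is tempered. By \eqref{sigma}, the $i$-th commutator of $Q$ with $A$ lies in $M^{c(1+i)}\Sigma_M^{m-i/2}$. To estimate $\pa^\alpha\Delta^k$ of the conjugate, stop the Lie expansion at an index $i\sim c'(1+|\alpha|+k)$. For $c'$ large, the order of the last commutator compensates the derivatives lost by the two flows in the integral remainder. All the terms are then bounded by $CM^{c''(1+|\alpha|+k)}$ in the required norm.
\end{proof}

\begin{lem}\label{lem:DN}{\bf (Dirichlet--Neumann)}
There is $\delta_0>0$, uniform for $h\geq1$, such that $G(\eta)-|D|$ is smoothing whenever $\eta$ is moderate and $\|\eta\|_{C^2(\T)}\leq\delta_0$. Under the latter bound, $X:H^5\to L^2$ is smooth and its derivatives are bounded on bounded sets.
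\end{lem}

\begin{proof}
Let $\psi+\im\tilde\psi$ be the trace of the complex potential, so that $G(\eta)\psi=-\tilde\psi_x$. Reflect the potential across the bottom and apply Cauchy's formula, with kernel $\frac12\cot\frac{z'-z}2$, at the boundary point $z=x+\im\eta(x)$. Modulo constants, its imaginary part reads
\[
\tilde\psi=-\cH\psi+\mathcal K_1\psi+\mathcal K_2\tilde\psi,
\]
where $\cH=-\im\operatorname{sign}D$. The kernels of $\mathcal K_1$, $\mathcal K_2$ are linear combinations of the real and imaginary parts of
\[
\pa_{x'}\log\frac{\sin\frac12(z'-z)}{\sin\frac12(x'-x)},\qquad
\pa_{x'}\log\sin\tfrac12(\bar z'-2\im h-z),\qquad z'=x'+\im\eta(x').
\]
The second one is absent if $h=+\infty$. These are smooth functions of $\eta$, $\eta_x$ and their divided differences, so $\mathcal K_1$, $\mathcal K_2$ are smoothing. At $\eta=0$, $\mathcal K_2$ is a multiplier of modulus $e^{-2h|j|}$. Hence $\|\mathcal K_2\|_{\cL(L^2)}$ stays away from $1$ if $\delta_0$ is small. Both claims follow from $G(\eta)=\pa_x(I-\mathcal K_2)^{-1}(\cH-\mathcal K_1)$ and Lemma \ref{lem:calc}.
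\end{proof}

\section{The linearized operator}\label{sec:red}

We call $(u,\omega,\kappa)$ the {\it data}; here $u$ need not be a solution, and $\kappa$ varies in a fixed compact subset of $(0,\infty)$. In this section we reduce
\[
\cL:=\od-\di X(u)
\]
to a diagonal operator, up to a smoothing remainder. No small divisor appears. Define
\begin{gather}
l:=\big\la\sqrt{1+\eta_x^2}\big\ra_x,\quad \sk:=\frac{\sqrt{1+\eta_x^2}}l,\quad
\beta:=\pa_x^{-1}(\sk-1),\quad q:=\sk(\tV-\gamma\eta)+\od\beta,\notag\\
\sm_{3/2}:=\sqrt\kappa\,l^{-3/2},\qquad \sm_1:=\la\sk q\ra_x,\qquad
\sm_{1/2}:=-\frac{\la\sk(q-\sm_1)^2\ra_x}{2\sm_{3/2}},\label{mr}
\end{gather}
where $\la\cdot\ra_x$ is the space average. The variable $y=x+\beta$ is the normalized arc length.

\begin{prop}\label{prop:red}{\bf (Reduction up to smoothing operators)}
There is a set $\cU_S$ of data, open in the $C^\infty$ topology, on which
\[
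W_0^{-1}\cL W_0=\od+\cD(\vf)+R_0(\vf),\qquad \cD=\im\sum\nolimits_r\sm_r(\vf)\Lambda_r+\cD_0(\vf),
\]
where $\cD_0$ is diagonal in the basis $e_{j,\sigma}$. Moreover:
\begin{enumerate}
\item For moderate data in $\cU_S$, the $W_0^{\pm1}$ are tempered, the $\sm_r$ are moderate, $\cD_0$ is a symbol of order $0$ and $R_0$ is smoothing.
\item $\cU_S$ contains $(0,(\Omega_j)_{j\in S},\kappa)$. If $u=0$, then $W_0=\cM$, $R_0=0$ and $\cD=\im\diag(\sigma\Omega_j)$.
\item Data in $\cU_S$, completed by a frequency $|\omega_J|\leq J^2$ with $J\notin S$, belong to $\cU_{S\cup\{J\}}$ and produce the same operators.
\end{enumerate}
The estimates are uniform for $0\leq g\leq1$, $|\gamma|\leq1$, $h\geq1$.
\end{prop}

\begin{rem}\label{rem:lip}
The following holds for each step of the construction. Taking $N=2$, we see that the outputs depend smoothly on the data; in particular they can be evaluated on formal power series. Next, let moderate data in a small neighborhood of a given point be changed by $\rho$ times a moderate increment $f$, with $\rho\leq N^{-c}$. Then each output changes by $\rho$ times an object of its own class. To see this, add $tN^{-c}f$ to the data and treat $t$ as one more parameter.
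\end{rem}

We use the next lemma twice. Write $\sm:=\sm_{3/2}$, let $Q$ be a symbol of order $0$, and consider the two cases:
\begin{itemize}
\item[(a)] $\cD_*=\im\sm\Lambda_{3/2}+q\pa_y$, and $\Pi$ is the projection on the diagonal blocks;
\item[(b)] $\cD_*=\im\sum_r\sm_r\Lambda_r$, all the operators are block diagonal, and $\Pi$ is the projection on the Fourier multipliers.
\end{itemize}

\begin{lem}\label{lem:elim}{\bf (Elimination)}
Suppose that $|Q|_0$, the numbers $|\omega_j|/j^2$, and the sums of the moduli of the Fourier coefficients of $\sm^{-1}$ and of the coefficients of $\cD_*$ are less than $C_0$. Then there is a symbol $Y$ of order $-1/4$, with $|Y|_0\leq1/2$, such that
\[
(I+Y)^{-1}(\od+\cD_*+Q)(I+Y)=\od+\cD_*+\Pi(Q+QY)+\text{smoothing}.
\]
The construction depends only on $C_0$, and $Y=0$ if $\Pi Q=Q$.
\end{lem}

\begin{proof}
Let $\Pi Y=0$. Multiplied on the left by $I+Y$, the remainder in the statement equals $\sm\,(\im[\Lambda_{3/2},Y]+\mathcal E(Y))$, where
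\[
\mathcal E(Y):=\sm^{-1}\big(\od Y+[\cD_*-\im\sm\Lambda_{3/2},Y]+(1-\Pi)(Q+QY)-Y\Pi(Q+QY)\big).
\]
Note that $\Pi\mathcal E(Y)=0$. Let $\chi_0$ be a smooth cut-off, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and put
\[
\chi_\ell(j):=\chi_0\Big(|j|^{-1/4}\Big(J_0+\sum_{k\in S}k^2|\ell_k|\Big)\Big).
\]
On the support of $\chi$ we have $|\vec\jmath\cdot\ell|\leq|j|^{1/4}$ and $|\omega\cdot\ell|\leq C_0|j|^{1/4}$. There the commutator with $\Lambda_{3/2}$ multiplies the entries of $Y$ by a factor $\mathtt d_\ell(j)$, of size $|j|^{3/2}$ in case (a) and of size $|\vec\jmath\cdot\ell||j|^{1/2}\geq|j|^{1/2}$ in case (b). We solve
\begin{equation}\label{fix}
Y=\im\chi\mathtt d^{-1}\mathcal E(Y)
\end{equation}
among the operators supported in the support of $\chi$.

In every term of \eqref{fix} containing $Y$, all the intermediate wave numbers are $j+O(|j|^{1/4})$. The map $\mathcal E$ loses at most $|j|$ in case (a) and $|j|^{1/4}$ in case (b). So the right hand side of \eqref{fix} gains the factor $|j|^{-1/4}\leq J_0^{-1}$. It is a contraction of the ball $|Y|_0\leq1/2$ if $J_0=J_0(C_0)$ is large, whatever $S$ is.

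Differentiating \eqref{fix} gives $|\pa^\alpha Y|_0\leq CN^{c|\alpha|}$. We now prove, by induction on $|\alpha|+k$, that
\[
|\pa^\alpha\Delta^kY|_{-k-1/4}\leq CN^{c(|\alpha|+k)}.
\]
Apply $\pa^\alpha\Delta^k$ to \eqref{fix}. Each difference of $\chi\mathtt d^{-1}$ gains $|j|^{-1}$, uniformly in $\ell$. The terms in which $\pa^\alpha\Delta^k$ does not fall entirely on one factor $Y$ satisfy the bound by induction. The others gain $1/4$ over the order of $\pa^\alpha\Delta^kY$, with a constant independent of $N$. Starting from the order $0$ and using this $4k+1$ times gives the bound.

What is left is $\sm(1-\chi)\mathcal E(Y)$. Since $|j|\leq C\la\ell\ra^4$ on the support of $1-\chi$, this operator is smoothing. Finally $(I+Y)^{-1}$ is tempered by Lemma \ref{lem:calc}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:red}]
{\sc Step 1.} Put $\hat\psi=\hat\phi+\tB\hat\eta$ and $\tilde\tV:=\tV-\gamma\eta$. By \eqref{shape}, in the variables $(\hat\eta,\hat\phi)$ the operator $\cL$ becomes
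\[
\od+\begin{pmatrix}\pa_x\tilde\tV&-G(\eta)\\
g+(\od\tB)+\tilde\tV\tB_x-\kappa\pa_x(l\sk)^{-3}\pa_x&\tilde\tV\pa_x-\gamma\pa_x^{-1}G(\eta)\end{pmatrix}.
\]
Next put $\hat\eta=\sk\,\eta'(y)$ and $\hat\phi=l^{-3/2}\psi'(y)$, with $y=x+\beta$. These changes of variables preserve the phase space. They are tempered, by the chain rule for $s\geq0$ and by duality for $s<0$. A diffeomorphism changes $\cH$ by a smoothing operator, whose kernel is of the first type in the proof of Lemma \ref{lem:DN}. Moreover $\sk\pa_y\sk^{-2}\pa_y\sk=\pa_y^2+\text{order }0$. We obtain
\[
\od-l^{-3/2}\di X(0)+q\pa_y+Q',
\]
where $Q'$ has order $0$ and its upper right entry is smoothing. Now $\cM$ is $\diag(1,|D|^{1/2})$ times an invertible multiplier of order $0$, and $\Omega_j-\sqrt\kappa|j|^{3/2}$ has order $0$. Conjugating by $\cM$ we thus reach case (a). Let $W_1$ be the composition of these changes of variables.

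{\sc Step 2.} Lemma \ref{lem:elim} gives $I+Y_1$, which makes the operator block diagonal up to a smoothing term. Smoothing terms remain such in the next steps.

{\sc Step 3.} We describe the first block; the second is its complex conjugate. Conjugate by $e^{A_1}$, where
\[
A_1:=\im|D|^{1/4}b|D|^{1/4},\qquad \tfrac32\sm\,b_y=\sm_1-q,\qquad\la b\ra_y=0.
\]
By Lemma \ref{lem:calc} the term of order one becomes $\sm_1\pa_y$. The term of order $1/2$ is $\im q'|D|^{1/2}$, with
\[
q'=\od b+qb_y-\tfrac12q_yb+\tfrac34\sm\big(b_y^2-\tfrac12bb_{yy}\big).
\]
Its average is $\la q'\ra_y=\la\frac32qb_y+\frac98\sm b_y^2\ra_y=\sm_{1/2}$. Then conjugate by $e^{A_2}$, where $A_2:=-\frac12(b'\cH+\cH b')$ and $\frac32\sm\,b'_y=\sm_{1/2}-q'$. This replaces $q'$ by $\sm_{1/2}$, and we reach case (b).

{\sc Step 4.} Lemma \ref{lem:elim} gives $I+Y_2$, and we set
\begin{equation}\label{W0}
W_0:=W_1(I+Y_1)e^{A_1}e^{A_2}(I+Y_2).
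\end{equation}
Fix $C_0>1$, independent of $S$, such that the hypotheses of Lemma \ref{lem:elim} hold at $u=0$, $\omega_j=\Omega_j$. Let $\cU_S$ be the set where they hold in Steps 2 and 4, and where $\sup_\vf\|\eta\|_{C^2}<\delta_0$. It is open by Remark \ref{rem:lip}. Items 2 and 3 are clear from the construction.
\end{proof}

The number $\delta_0$ will be decreased once more in Lemma \ref{lem:self}, independently of $S$.

\section{Nash--Moser theorem and measure estimates}\label{sec:NM}

\paragraph{The extended system.}
We look at the same time for a torus and for the reduction of its linearized operator. Let $\mathfrak P$ be the Banach space of the multipliers $\im\sum_rp_r\Lambda_r+p_0$, with $p_r\in\R$ and $p_0$ diagonal and bounded. Let $\fK$ be the space of compact operators on $L^2$, and let $\fK_1$ be the Banach algebra of those whose commutators with the $\Lambda_r$ are compact. A {\it state} is
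\[
w=(u,\omega,\kappa,p,V,Z),
\]
where the data belong to $\cU_S$, $p\in C^\infty(\T^\nu,\mathfrak P)$, $V^{\pm1}\in I+C^\infty(\T^\nu,\fK_1)$, and $Z(\vf)\in\fK$ has only entries of label $0$. We put
\[
R:=e^pR_0e^{-p},\qquad W:=W_0e^{-p}V,\qquad \cN:=\od+\la\cD\ra_\vf+Z,
\]
and we define the error $F=(F_1,F_2,F_3)$ by
\begin{gather*}
F_1:=\od u-X(u),\qquad F_2:=\cD-\la\cD\ra_\vf-\od p,\\
F_3:=\od V+[\la\cD\ra_\vf,V]+RV-VZ\,.
\end{gather*}
Its size $|F|$ is the supremum over $\vf$ of its norm in $L^2\times\mathfrak P\times\fK$. If $w$ is moderate and stays near a given state, then $e^{\pm p}$ and $W^{\pm1}$ are tempered, $R$ is smoothing, and $F$ is moderate. Remark \ref{rem:lip} applies to these objects too. By construction
\begin{equation}\label{conj}
W^{-1}\cL W=\cN+V^{-1}(F_2V+F_3).
\end{equation}

We write $\cN=\od+\im\diag(\sigma\mu_j)+B$. Here $\mu_j:=\omega_j$ for $j\in S$, and $B$ has label $0$ and acts on the sites of $S$ only. Thus $B$ is a constant matrix in the basis $E_{j,\sigma}$, and it maps $\E^\pm$ into $\E^\mp$. The normal frequencies are real, and
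\begin{equation}\label{mu}
\mu_j=m_{3/2}|j|^{3/2}+m_1j+m_{1/2}|j|^{1/2}+\fr_j\quad(j\notin S),\qquad m_r:=\la\sm_r\ra_\vf\,.
\end{equation}
The sequence $\fr$ is the sum of a symbol of order $0$ and of a sequence tending to zero. Writing $m:=(m_{3/2},m_1,m_{1/2})$, we have
\begin{equation}\label{mun}
\mu\cdot n=\bc(n)\cdot(\omega,m)+\sum_{j\notin S}n_j\fr_j\,.
\end{equation}
By \eqref{weight}, for a divisor,
\begin{equation}\label{large}
\|n\|\geq C\la\ell(n)\ra\quad\Longrightarrow\quad|\mu\cdot n|\geq\|n\|/C\,.
\end{equation}
Finally define $P:\R^S\to\E^-$ by $P\hat\omega:=\Pi_\E W^{-1}(\hat\omega\cdot\pa_\vf u)$. From $\cL\pa_\vf u=\pa_\vf F_1$ and \eqref{conj} we get
\begin{equation}\label{BP}
BP=\Pi_\E\big(W^{-1}\pa_\vf F_1-V^{-1}(F_2V+F_3)W^{-1}\pa_\vf u\big).
\end{equation}
In particular, if $F=0$ and $P$ is invertible, then $B$ vanishes on $\E^-$, and so $B^2=0$.

\paragraph{Homological equations.}
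Suppose that $B$ vanishes on $\E^-$. On the modes of label $n$ the inverse of $\cN$, and on the entries of label $n$ the inverse of $[\cN,\cdot\,]$, are given by
\begin{equation}\label{inv}
\sum_{k=0}^2(\im\mu\cdot n)^{-k-1}(-B)^k,
\end{equation}
where in the second case $B$ stands for $[B,\cdot\,]$. Each Fourier coefficient of a momentum preserving operator is a weighted shift, so its norm is comparable with the supremum of its entries. A commutator with $\Lambda_r$ multiplies an entry by $O(\|n\|)$. In view of \eqref{large}, a polynomial lower bound on the $|\mu\cdot n|$ therefore gives an inverse of $[\cN,\cdot\,]$ from $\fK$ to $\fK_1$, with a polynomial loss in $\ell$ only.

We always correct a state by the same three operations.
\begin{itemize}
\item[(E1)] For $f$ anti-reversible, the equation $\cL\hat u+\hat\omega\cdot\pa_\vf u=f$ is solved, up to the last term of \eqref{conj}, by
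\[
\hat\omega=P^{-1}\Pi_\E W^{-1}f,\qquad \hat u=W\cN^{-1}W^{-1}(f-\hat\omega\cdot\pa_\vf u).
\]
\item[(E2)] The equation $F_2=0$ is solved by adding $(\od)^{-1}F_2$ to $p$. The harmonics $\ell$ of $F_2$ are divisors.
\item[(E3)] With $Q:=V^{-1}F_3$, the pair $V(I+Y)$, $Z+Z'$ solves $F_3=0$ if
\[
[\cN,Y]-Z'=-Q-QY+YZ'.
\]
We solve this equation by Picard iteration. The part of label $0$ determines $Z'$, and the rest determines $Y$ through \eqref{inv}.
\end{itemize}

\paragraph{Non-degeneracy.}
\begin{defn}
A smooth or formal family of states $w(\lambda)$ is {\it non-degenerate} at $\lambda_*$, with index $k_0\geq1$, if
\begin{itemize}
\item[(N1)] the Taylor polynomials of degree $k_0$ of the $\nu+3$ functions $(\omega,m)$ are linearly independent;
\item[(N2)] for every divisor $n$, the Taylor polynomial of degree $k_0$ of $\mu\cdot n$ is not zero.
\end{itemize}
\end{defn}

For a smooth family, (N1) gives on a ball around $\lambda_*$
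\begin{equation}\label{trans}
\max_{|\alpha|\leq k_0}|\pa_\lambda^\alpha(\bc\cdot(\omega,m))|\geq|\bc|/C\qquad\text{for all }\bc\in\R^{\nu+3}.
\end{equation}
We call a label $n\neq0$ {\it large} if $|\bc(n)|\geq C_1\ord n$. By \eqref{mun}, if $C_1$ is large enough, every large label satisfies
\begin{equation}\label{trans2}
\max_{|\alpha|\leq k_0}|\pa_\lambda^\alpha(\mu\cdot n)|\geq\|n\|/C,\qquad
\|\mu\cdot n\|_{C^{k_0+1}}\leq C\|n\|\,.
\end{equation}
All but finitely many divisors are large. Consequently it suffices to check (N1) and (N2) on the full Taylor series, and then \eqref{trans2} holds for all the divisors on a smaller ball. The bounds \eqref{trans}, \eqref{trans2} are stable under changes of $(\omega,m,\fr)$ which are small in $C^{k_0+1}$. By R\"ussmann's sublevel estimate \cite[Theorem 17.1]{Ru}, \eqref{trans2} implies
\begin{equation}\label{meas}
|\{\lambda:\ |\mu\cdot n|\leq\epsilon\}|\leq C\epsilon^{1/k_0}\,.
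\end{equation}

A {\it KAM family} $(w,\cC)$ consists of a smooth family of states on a ball, satisfying \eqref{trans} and, for all divisors, \eqref{trans2}, and of a measurable set $\cC$ on which $F=0$ and $P$ is invertible. By \eqref{meas} and the Borel--Cantelli lemma, at almost every point of $\cC$ the vector $\omega$ is Diophantine and
\begin{equation}\label{mel}
|\mu\cdot n|\geq\|n\|^{-\tau}/C\quad\text{for all divisors},\qquad\tau:=k_0(\nu+7).
\end{equation}
The solution $u(\omega t,x)$ is linearly stable by \eqref{conj}, because $W(\vf)$ is an isomorphism of $H^s\times H^s$ onto $H^s\times H^{s-1/2}$, uniformly in $\vf$.

\begin{thm}\label{thm:NM}{\bf (Nash--Moser)}
Given a state $w_*$ and integers $d,k_0,s$, there is $K$ with the following property. Let $w_0(\lambda)$, $\lambda\in\R^d$, be a smooth family with $w_0(\lambda_*)=w_*$, non-degenerate at $\lambda_*$ with index $k_0$. Let $N_0$ be large enough, and let $\mathcal O$ be a compact subset of a sufficiently small fixed ball around $\lambda_*$. Suppose that
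\[
|F(w_0)|\leq N_0^{-K},\qquad|P^{-1}|\leq N_0
\]
on the $N_0^{-1}$-neighborhood of $\mathcal O$. Then there is a KAM family $(w,\cC)$, with the same function $\kappa(\lambda)$, such that
\[
\cC\subset\mathcal O,\qquad|\mathcal O\setminus\cC|\leq N_0^{-1},\qquad\|w-w_0\|_{C^s}\leq N_0^{-1}.
\]
\end{thm}

The proof is given in Section \ref{sec:proofNM}. Since $K$ does not depend on $w_0$, we may take as $w_0$ a sufficiently long truncation of a non-degenerate formal solution of $F=0$.

\section{Bifurcation from the flat surface}\label{sec:flat}

\subsection{The formal solution}

Let $\kappa$ be either fixed, or a parameter near $\kappa_*$. Likewise let $\zeta\in(0,\infty)^S$ be fixed, or a parameter near $\zeta_*$. We call a divisor {\it resonant} if $\Omega\cdot n=0$ at $\kappa_*$, and we assume:
\begin{itemize}
\item[(H1)] A resonant divisor has $|n|_1\geq6$. If $\kappa$ is a parameter, it satisfies $\Omega\cdot n=0$ for all $\kappa$.
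\end{itemize}
We expand in powers of $\ep$, starting from $u=\ep u^{\rm lin}_\zeta$, $\omega_j=\Omega_j$, $p=Z=0$, $V=I$. The terms of order $\ep^k$ are trigonometric polynomials in $\vf$, of degree at most $k$ and with the parity of $k$. By (H1) we can solve $F_1=0$ up to the order $\ep^4$, the component in $\E$ being absorbed by $\omega$. We can also solve $F_2=F_3=0$ up to the order $\ep^2$. We obtain $w^{\rm app}$ such that
\begin{equation}\label{app}
F_1=O(\ep^5),\qquad F_2,F_3=O(\ep^3),\qquad \mu_j=\Omega_j+\ep^2\mu_j'+O(\ep^3).
\end{equation}
Moreover $B=O(\ep^2)$, and $\ep^{-1}P$ is invertible at $\ep=0$. Our second assumption is:
\begin{itemize}
\item[(H2)] $\mu'\cdot n\neq0$ at $(\kappa_*,\zeta_*)$ for every resonant divisor.
\end{itemize}

\begin{lem}\label{lem:formal}
Under {\rm(H1)} and {\rm(H2)} there is a formal series in $\ep$ which solves $F=0$, with $u=\ep u_\zeta^{\rm lin}+O(\ep^2)$, with $\ep^{-1}P$ invertible, and with $\mu_j$ as in \eqref{app}. Each of its coefficients is smooth near $(\kappa_*,\zeta_*)$. No divisor has $\mu\cdot n$ equal to the zero series.
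\end{lem}

\begin{proof}
All the coefficients will be trigonometric polynomials in $\vf$. By \eqref{large}, each order thus involves finitely many non-vanishing conditions. By \eqref{BP}, $B=O(\ep^3)$ on $\E^-$, and we remove this part from $Z$. Since $B=O(\ep^2)$, the inverses \eqref{inv} lose at most $\ep^{-2}$.

If $f=O(\ep^k)$, then (E1) at $w^{\rm app}$ gives $\hat u=O(\ep^{k-2})$ and $\hat\omega=O(\ep^{k-1})$, with an error $O(\ep^3)\hat u=O(\ep^{k+1})$. We start from $k=5$. The accumulated correction is then $O(\ep^3)$, so the nonlinear error is $O(\ep^{k+1})$ as well. Iterating, we solve $F_1=0$ with $u=u^{\rm app}+O(\ep^3)$.

The differential of $\cD$ at $u=0$ vanishes. Indeed it preserves the harmonics $\ell$, while $\vec\jmath\cdot\ell\neq0$ for those of $u$ and $\vec\jmath\cdot\ell=0$ for those of $\cD$. Hence $\cD-\la\cD\ra_\vf=O(\ep^2)$, and it has degree at most $3$ modulo $\ep^4$. Its resonant harmonics are therefore $O(\ep^4)$, and (E2) gives $p=O(\ep^2)$.

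Since $R_0=O(\ep)$, we still have $F_3=O(\ep^3)$, also after removing again the restriction of $B$ to $\E^-$. The iteration (E3) then gives $Y=O(\ep)$, $Z'=O(\ep^3)$, and it gains one power of $\ep$ at each step.
\end{proof}

\subsection{Transversality for arbitrary sites}

Here $g>0$, and the parameter is $\lambda=(\kappa,\zeta,\ep)$. By reflection we may assume $\gamma\leq0$. By \eqref{disp},
\[
\Omega_j=\frac\gamma2\tanh(hj)+\sqrt{j^2G_j}\,\sqrt{\kappa+\kappa_j},\qquad
\kappa_j:=\frac g{j^2}+\frac{\gamma^2G_j}{4j^4}.
\]
The $\kappa_j$ are positive and strictly decreasing in $|j|$. Looking at the branch points, we see that the functions $1$, $\sqrt\kappa$ and $\sqrt{\kappa+\kappa_j}$, $j>0$, are linearly independent. So a label $n\neq0$ of zero momentum with $\Omega\cdot n\equiv0$ satisfies
\begin{equation}\label{res}
n_{-j}=-n_j,\qquad\sum_{j>0}jn_j=0,\qquad\gamma\sum_{j>0}n_j\tanh(hj)=0.
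\end{equation}
This forces $|n|_1\geq6$. Hence (H1) holds for all but countably many $\kappa_*$. For these values the Birkhoff normal form of $H$ has a quartic part $H_4(I)$ which depends only on the actions $I_j=|z_j|^2$. Computing the Floquet exponents in the Birkhoff coordinates gives $\mu_j'=\pa_{I_j}H_4$. Here $I_k$ is $\zeta_k^2$ times a positive analytic function of $\kappa$ for $k\in S$, and $I_k=0$ otherwise.

\begin{lem}\label{lem:pole}{\bf (Second harmonic resonance)}
Let $k\in S$, $k>0$, and let $\theta$ be a finitely supported real sequence. If the coefficient of $\zeta_k^2$ in $\mu'\cdot\theta$ has no pole at any $\kappa>0$, then $\theta_k=2\theta_{2k}$.
\end{lem}

\begin{proof}
The poles of $H_4$ come from the cubic monomials $z_jz_{j'}\bar z_{j+j'}$. Such a monomial contributes a quadratic form in its own actions, divided by $\Omega_j+\Omega_{j'}-\Omega_{j+j'}$. In particular $\mathtt h\,z_k^2\bar z_{2k}$ contributes a non-zero multiple of
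\begin{equation}\label{polar}
|\mathtt h|^2\,\frac{I_k^2-4I_kI_{2k}}{2\Omega_k-\Omega_{2k}}\,.
\end{equation}
It suffices to find $\kappa>0$ where \eqref{polar} has a pole and no other triad containing $k$ is resonant. Indeed the polar part of the coefficient is then proportional to $2\theta_k-4\theta_{2k}$.

For $\xi>0$ let $\Gamma_\xi:=\xi\coth(h\xi)$. By \eqref{disp}, the phase speed $\sfc(\xi)=\Omega_\xi/\xi$ is less than $\sfc_0>0$ if and only if
\[
\sfc_0^2\Gamma_\xi-\gamma\sfc_0-g-\kappa\xi^2>0.
\]
The function $\Gamma_\xi$ is increasing. It is strictly concave in $\xi^2$, by the partial fraction expansion of $\coth$. Hence $\sfc(\xi)$ is strictly quasi-convex, and it is decreasing if $\kappa=0$. Since $\sfc(2k)>\sfc(k)$ for large $\kappa$, there is $\kappa>0$ with $\sfc(k)=\sfc(2k)=:\sfc_0$. For this value $\sfc<\sfc_0$ on $(k,2k)$, and $\sfc>\sfc_0$ outside $[k,2k]$.

In a resonant triad with $j,j'>0$, the speed $\sfc(j+j')$ is a weighted mean of $\sfc(j)$ and $\sfc(j')$. If $j+j'=k$, or if $j<j'=k$, it is smaller than both. If $j>j'=k$, it is larger than both. Triads with $jj'<0$ are never resonant, because by \eqref{disp} $\Omega_j$ increases with $|j|$ on each half line. So only $j=j'=k$ remains.

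The cubic part of \eqref{ham} is
\[
\frac12\int_\T\Big(\eta\big(\psi_x^2-(G(0)\psi)^2\big)-\gamma\psi_x\eta^2+\frac{\gamma^2}3\eta^3\Big)\di x.
\]
On the two resonant modes, $G(0)\psi=-\sfc_0\eta_x$ and $\psi_x=\sfc_0\Gamma_{|D|}\eta$. Therefore $\mathtt h$ is a non-zero multiple of
\[
\sfc_0^2(\Gamma_k^2+2\Gamma_k\Gamma_{2k}-3k^2)-\gamma\sfc_0(2\Gamma_k+\Gamma_{2k})+\gamma^2.
\]
This is positive, since $\Gamma_\xi\geq\xi$ and $\gamma\leq0$.
\end{proof}

\begin{lem}\label{lem:ND1}{\bf (Non-degeneracy I)}
For almost every $(\kappa_*,\zeta_*)$, the assumptions {\rm(H1)}, {\rm(H2)} hold and the formal solution is non-degenerate at $(\kappa_*,\zeta_*,0)$.
\end{lem}

\begin{proof}
For (H2), by analyticity it suffices to exclude a divisor which satisfies \eqref{res} and $\mu'\cdot n\equiv0$. By Lemma \ref{lem:pole}, such a divisor has $kn_k=2kn_{2k}$ for all positive $k\in S$. If $\gamma=0$, by reflection the same holds when $-k\in S$. So the positive part of the support of $n$ splits into chains $j,j/2,\dots,j/2^{i-1}$, along which $kn_k$ is constant. The top $j$ of a chain is not in $S$, and if $\gamma=0$ neither is $-j$. Zero momentum requires at least two chains. For $\gamma=0$ this contradicts $\ord n\leq2$.

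For $\gamma<0$ there are exactly two chains, with tops $j<j'$ and lengths $i$, $i'$. They satisfy $n_j=-n_{j'}=\pm1$ and $ij=i'j'$, so that $i>i'$. The last condition in \eqref{res} says that $\tanh(hk)/k$ has the same mean on both chains. But this function is strictly decreasing, so its mean on the first chain is larger. This proves (H2), and hence (N2).

For (N1), suppose that $\sum_{j\in S}\theta_j\omega_j+\sum_r\vartheta_rm_r$ is the zero series. At $\ep=0$ we get $\vartheta_{3/2}=0$ and $\theta_{-j}=-\theta_j$, where $\theta$ is extended by zero. By \eqref{mr} and \eqref{disp}, the coefficients of $\ep^2\zeta_k^2$ in $m_1$ and $m_{1/2}$ are
\[
\frac{k\Omega_k}2\qquad\text{and}\qquad-\frac{k^2(g+\kappa k^2)^2}{4\sqrt\kappa\,\Omega_k^2}.
\]
They have no pole at $\kappa>0$. Lemma \ref{lem:pole}, applied to the largest $k$ in the support of $\theta$, shows that $\theta=0$. Finally these two functions are linearly independent, because only the second one is unbounded as $\kappa\to0$.
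\end{proof}

\subsection{Transversality near the pure capillary waves}

Let $S=\{1\}$, $\zeta=1$, $\kappa=1$. The only parameter is now $\ep$. For $g=\gamma=0$ and $h=+\infty$, the steady waves are those of Crapper \cite{Cr}. The conformal parametrization $z(\alpha)$ of the surface and the speed $\omega$ are
\[
z_\alpha=\Big(\frac{1+Ae^{-\im\alpha}}{1-Ae^{-\im\alpha}}\Big)^2,\qquad\omega^2=\frac{1-A^2}{1+A^2}.
\]
Both $|z_\alpha|$ and $|z_\alpha|^{-1}$ have mean value $l=(1+3A^2)/(1-A^2)$. In the moving frame the surface particles have speed $\omega/|z_\alpha|$. Hence $q=\omega-\omega/(l|z_\alpha|)$, while $\di y=|z_\alpha|\di\alpha/l$. Then \eqref{mr} gives
\begin{equation}\label{crapper}
\omega=\sqrt{\frac2{l+1}},\qquad m_{3/2}=l^{-3/2},\qquad m_1=\omega(1-l^{-2}),\qquad m_{1/2}=-(l-1)l^{-5/2}.
\end{equation}
If $\eta=\ep\cos x+O(\ep^2)$, then $l=1+\ep^2/4+\dots$. The coefficients of $\ep^2$ in \eqref{crapper} are thus
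\begin{equation}\label{numbers}
(\omega',m'_{3/2},m_1',m'_{1/2})=\big(-\tfrac1{16},\,-\tfrac38,\,\tfrac12,\,-\tfrac14\big).
\end{equation}

\begin{lem}\label{lem:ND2}{\bf (Non-degeneracy II)}
If $g$, $|\gamma|$ and $1/h$ are small enough, then {\rm(H1)}, {\rm(H2)} hold and the formal solution is non-degenerate at $\ep=0$.
\end{lem}

\begin{proof}
First let $g=\gamma=1/h=0$. For a divisor, $\Omega\cdot n=\sum_{j\neq1}n_jf(j)$, where $f(j):=|j|^{3/2}-j$. For $j\neq0,1$ the function $f$ is positive, and it is monotone on each half line. Suppose that $f(j)=f(-j')$ with $j,j'>0$. Then $j^{3/2}-j'^{3/2}$ is a non-zero integer, so $j=i^2$ and $j'=i'^2$ are squares, and $i^2(i-1)=i'^2(i'+1)$. This is impossible both for $i\leq i'$ and for $i>i'$. So there are no resonant divisors.

As $(g,\gamma,1/h)\to0$ we have $\sup_j|\Omega_j-|j|^{3/2}|\to0$. By \eqref{large}, for any given $L$ the resonant divisors eventually satisfy $|n_1|\geq L$. This gives (H1). A resonant divisor has
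\[
\sum_{j\neq1}n_j|j|^{3/2}=-n_1\Omega_1+O(1),\qquad\sum_{j\neq1}n_jj=-n_1,\qquad
\sum_{j\neq1}n_j|j|^{1/2}=O(|n_1|^{1/3}).
\]
The coefficients of $\ep^2$ in the $\fr_j$ are bounded, uniformly in $j$ and in the physical parameters. Indeed Proposition \ref{prop:red} is uniform, and so are the lower bounds on the $|\Omega\cdot n|$ used for $w^{\rm app}$. By \eqref{mun},
\[
\mu'\cdot n=n_1(\omega'-\Omega_1m'_{3/2}-m_1')+O(|n_1|^{1/3}).
\]

Up to a reparametrization of $\ep$, the series $(u,\omega)$ is the Stokes expansion, each coefficient of which is continuous in $(g,\gamma,1/h)$. By \eqref{numbers} the factor of $n_1$ tends to $-3/16$. This proves (H2), and hence (N2).

The functions \eqref{crapper} span the same space as $(l+1)^{-1/2}$, $l^{-2}(l+1)^{-1/2}$, $l^{-3/2}$ and $l^{-5/2}$. So they are linearly independent. This is an open condition on finitely many Taylor coefficients, and (N1) follows.
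\end{proof}

\section{Adding one frequency}\label{sec:add}

\begin{prop}\label{prop:add}
Let $(w,\cC)$ be a KAM family with sites $S$. For almost every $\lambda_*\in\cC$ and all large $J\in\N$, there is a non-degenerate formal solution of $F=0$ with sites $S':=S\cup\{J\}$, in the variables $(\lambda-\lambda_*,a)$. At $a=0$ it is the Taylor series of $w$, with $\omega_J=\mu_J$. The coefficient of $a$ in $u$ is a positive multiple of $W(E_{J,+}+E_{J,-})$. After dividing its last column by $a$, the matrix $P$ is invertible.
\end{prop}

The proof occupies this section. The notions $\bc(n)$, $\ord n$ and ``large'' refer to $S$, while $\|n\|'$ is the weight relative to $S'$. A smooth function is flat at the density points of its zero set. There are countably many labels, and polynomially many pairs $(J,n)$ with $n$ a divisor for $S'$ and $J+\|n\|'\leq L$. Using \eqref{meas}, we see that almost every $\lambda_*\in\cC$ has the following properties.
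\begin{itemize}
\item[(G1)] $F(w(\lambda))$ is flat at $\lambda_*$, and \eqref{mel} holds at $\lambda_*$.
\item[(G2)] Every function $\mu\cdot n$ which vanishes at $\lambda_*$ is flat there.
\item[(G3)] There are $C,\tau'$ such that $|\mu\cdot n|\geq(J+\|n\|')^{-\tau'}/C$ at $\lambda_*$, for all $J$ and all large divisors for $S'$.
\end{itemize}
We fix such a point and write $u_*:=u(\lambda_*)$ and $e_J:=e_{J,+}$.

Define $\tilde\mu_J$ by $\la\cD\ra_\vf e_J=\im\tilde\mu_Je_J$. Since $F_3=0$ and $R$ is smoothing,
\[
(\cN-\im\tilde\mu_J)V^{-1}e_J=V^{-1}Re_J=O(J^{-\infty})\quad\text{in }C^\infty.
\]
The coefficient of $V^{-1}e_J$ on $e_J$ tends to $1$, because $V^{-1}-I$ is compact. Looking first at this coefficient, and then using \eqref{mel} for the others, we find
\begin{equation}\label{high}
\mu_J=\tilde\mu_J+O(J^{-\infty}),\qquad Ve_J=\mathtt v_Je_J+O(J^{-\infty}),
\end{equation}
with constants $\mathtt v_J\to1$. As $\cD_0$ is a symbol of order $0$, it follows that $\Delta^2\mu_j\sim\frac34m_{3/2}j^{-1/2}$. In particular $\mu_j$ is strictly convex for large $j>0$.

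\subsection{Non-resonance and the formal solution}

\begin{lem}\label{lem:nonres}{\bf (Non-resonance of a high site)}
If $J$ is large, then $\mu\cdot n\neq0$ at $\lambda_*$ for every divisor $n$ for $S'$.
\end{lem}

\begin{proof}
Write $n=\ell+k\mathbf 1_J+\sigma\mathbf 1_j+\sigma'\mathbf 1_{j'}$ with $j,j'\notin S'$, where an absent index is set equal to $0$. The case $k=0$ is \eqref{mel}, so we may assume $k\geq1$. Suppose that $\mu\cdot n=0$. By (G2), \eqref{trans} and \eqref{mun},
\begin{equation}\label{cn}
|\bc(n)|\leq C\max_{|\alpha|\leq k_0}|\pa_\lambda^\alpha(k\fr_J+\sigma\fr_j+\sigma'\fr_{j'})|\leq Ck.
\end{equation}
Therefore, with constants independent of $J$ and $k$,
\begin{equation}\label{three}
kJ+\sigma j+\sigma'j'=O(k),\qquad kJ^r+\sigma|j|^r+\sigma'|j'|^r=O(k)\quad(r=\tfrac12,\tfrac32).
\end{equation}
The signs cannot both be positive. We take $\sigma'=-1$, and $|j|\leq|j'|$ if also $\sigma=-1$. If $\sigma=1$, then
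\[
k(\sqrt J-C)\leq|j'-j|^{1/2}\leq\sqrt{k(J+C)},
\]
so $k=1$. If $\sigma=-1$, the inequality $(|j|^{1/2}+|j'|^{1/2})^3\leq4(|j|^{3/2}+|j'|^{3/2})$ gives $k^3\leq(4+o(1))k$, so $k\leq2$.

Let $k=1$. We square the relation with $r=\frac12$ and compare it with the first one. For $\sigma=1$ we get $\sqrt{J|j|}\leq C(\sqrt J+\sqrt{|j|})$. For $\sigma=-1$ we get $\sqrt{|jj'|}\leq C\sqrt J$, and $|j'|\geq J/3$. In both cases $j=O(1)$. Then $j'=J+O(1)$ and $j'^{3/2}=J^{3/2}+O(1)$. Hence $j'=J$, which is excluded.

Let $k=2$ and $\sigma=-1$. The cubic inequality above is asymptotically an equality, so \eqref{three} gives $j,j'=J(1+o(1))$. By the description of $\fr$ after \eqref{mu}, which also holds for its derivatives in $\lambda$, the middle term of \eqref{cn} is $o(1)$. Thus $\ell=0$ and $j+j'=2J$. But then $\mu\cdot n=2\mu_J-\mu_j-\mu_{j'}<0$, by strict convexity.
\end{proof}

For fixed $J$ and $n_J$, only finitely many divisors for $S'$ are not large. By Lemma \ref{lem:nonres} and (G3), the inverses \eqref{inv} at $\lambda_*$ act on the smooth functions and operators which are trigonometric polynomials in $\vf_J$. By Neumann series, the inverses also exist on formal series with such coefficients.

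By Proposition \ref{prop:red}-3 and (G1), the Taylor series of $w$, with $\omega_J:=\mu_J$, is a formal solution with sites $S'$. We look for $u=\sum a^ku^{(k)}$ and $\omega=\sum a^k\omega^{(k)}$, where $u^{(1)}$ is a positive constant times $W(E_{J,+}+E_{J,-})$. At the order $k\geq2$ the equation is
\[
\cL u^{(k)}+\sum_{j\in S}\omega^{(k)}_j\pa_{\vf_j}u^{(0)}+\omega_J^{(k-1)}\pa_{\vf_J}u^{(1)}=\text{known terms}.
\]
The images under $\Pi_\E W^{-1}$ of the $\pa_{\vf_j}u^{(0)}$ and of $\pa_{\vf_J}u^{(1)}$ form a basis of the new space $\E^-$. So this equation is solved as in (E1). The term $u^{(k)}$ has degree at most $k$ in $\vf_J$, and the parity of $k$. In particular the frequencies are even in $a$. Then (E2) and (E3), where $Q=O(a)$, give $p$, $V$ and $Z$. This formal solution satisfies (N2) by Lemma \ref{lem:nonres}. It remains to prove (N1).

\subsection{Self-interaction of a short ripple}

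We denote by a prime the coefficient of $a^2$ at $\lambda=\lambda_*$.

\begin{lem}\label{lem:self}
If $\delta_0$ is small enough, depending only on the range of $\kappa$, then $u^{(1)}$ can be normalized so that, for large $J$,
\[
\omega_j'=O(J)\quad(j\in S),\qquad m_r'=O(J),\qquad
\omega_J'-\sum\nolimits_rJ^rm_r'\geq\tfrac1{32}\sqrt\kappa\,J^{3/2}.
\]
\end{lem}

\begin{proof}
We write $O_*$ for a quantity bounded by $C\delta_0+o(1)$ as $J\to\infty$, where $C$ depends only on the range of $\kappa$. With $y$ and $b$ as in Section \ref{sec:red}, let
\[
\Phi:=Jy+J^{1/2}b-\sum\nolimits_rp_r(\vf)J^r.
\]
A {\it packet of harmonic $k\in\Z$} is a function $e^{\im k\Phi}(J^{-1}f_1,J^{-1/2}f_2)$ whose amplitude $(f_1,f_2)$ is a traveling function, bounded in $C^\infty$ uniformly in $J$.

{\sc Step 1: the Floquet solution.} We compute $We_J$ from \eqref{W0} and \eqref{high}. Let $\Psi:=Jy+tJ^{1/2}b$. For a symbol $A$ of order $m$, Taylor's formula in $j$ expands $e^{-\im\Psi}A(e^{\im\Psi}f)$ to any order, the $i$-th term being $O(J^{m-i/2})$ in $C^\infty$. So $Y_1$ and $Y_2$ change amplitudes by $o(1)$. For $A_1$ the expansion begins with $\im(J^{1/2}b+\frac t2bb_y)f$. We solve the transport equations in $t$ to any order, and we bound the remainder by Lemma \ref{lem:calc}. We find that $e^{A_1}$ adds $J^{1/2}b$ to the phase and preserves the modulus of the amplitude up to $o(1)$. The flow $e^{A_2}$ preserves it as well, and $e^{-p}$ does not depend on $x$. Hence $v:=\text{const}\cdot J^{-1}We_J$ is a packet of harmonic $1$, with amplitude
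\[
\tfrac\varsigma2\big(\sk,\,-\im\sqrt\kappa\,l^{-3/2}\big)+o(1),
\]
where $|\varsigma|$ does not depend on $x$ and is bounded below. We have $(\cL-\im\mu_J)v=0$, so that $\cW(v,\bar v)$ is constant in $\vf$. Thus $|\varsigma|^2l^{-3/2}$ is constant up to $o(1)$. We normalize $v$ so that $|\varsigma|=1+O_*$, and we take $u^{(1)}=ve^{-\im\vf_J}+\text{c.c.}$

{\sc Step 2: calculus of packets.} On $e^{\im k\Phi}f$, the operators
\[
J^{-1}\pa_x,\qquad J^{-1}G(\eta_*),\qquad J^{-3/2}(\od-\im k\mu_J)
\]
multiply $f$ by $\im k\sk$, $|k|\sk$ and $-\im k\sm_{3/2}$, respectively, up to $J^{-1/2}$ times an operator bounded on $C^\infty$. This follows from Lemma \ref{lem:DN} and from $F_2=0$, and it holds for $k=0$ too.

By \eqref{shape}, the derivatives of $G$ are built from $G(\eta_*)$, $\pa_x$ and products, with one more operator of order one for each variation of $\eta$. Hence $\di^iX(u_*)$ maps packets to $J^{3/2}$ times a packet, and the harmonics add up. The leading amplitude is multilinear in the given amplitudes, with coefficients which are universal smooth functions of $\kappa$, $\pa_x\eta_*$ and $l$. The terms containing $g$, $\gamma$, $\psi_*$ or higher derivatives of $\eta_*$ are of lower order. So, up to $O_*$, the computations below are those for the pure capillary wave $\eta=aJ^{-1}\cos(Jx-\vf_J)+\dots$ on deep water at rest.

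{\sc Step 3: second order.} We have $u^{(2)}=v_0+(v_2e^{-2\im\vf_J}+\text{c.c.})$. Writing $\omega'$ for $(\omega'_j)_{j\in S}$,
\[
\cL v_0+\omega'\cdot\pa_\vf u_*=\di^2X[v,\bar v],\qquad(\cL-2\im\mu_J)v_2=\tfrac12\di^2X[v,v].
\]
The first right hand side is $O(J)$ in $C^\infty$, and the solution operator (E1) does not depend on $J$. Thus $(v_0,\omega')=O(J)$ in $C^\infty$.

On packets of harmonic $2$, the leading part of $J^{-3/2}(\cL-2\im\mu_J)$ is a matrix with determinant $4\kappa+O_*$. So the second equation is solved by a packet, up to an error $O(J^{-i})$ with $i$ arbitrary. The divisors which occur are $\ell+\sigma\mathbf 1_j-2\mathbf 1_J$. They are large when $J$ is large, because $|j|=2J+O(1)$ and $|j|^{3/2}=2J^{3/2}+O(1)$ are incompatible. By (G3), the inverse of $\cL-2\im\mu_J$ loses only a fixed power of $J$ in each $C^s$ norm. Hence $v_2$ is itself a packet, and its leading amplitude is obtained by inverting that matrix.

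{\sc Step 4: third order.} The harmonic $e^{-\im\vf_J}$ of the equation for $u^{(3)}$ is
\[
(\cL-\im\mu_J)v_1-\im\omega_J'v=\big(\di^2X[v_0,v]-\omega'\cdot\pa_\vf v\big)+\big(\di^2X[v_2,\bar v]+\tfrac12\di^3X[v,v,\bar v]\big).
\]
The functional $\la\cW(\cdot,\bar v)\ra_\vf$ annihilates the first term, because $\di X(u_*)$ is Hamiltonian. So $\omega_J'=\dot\mu_J+\omega_J^{\rm osc}$, according to the two brackets. Likewise $m_r'=\dot m_r+m_r^{\rm osc}$, where $\dot m_r$ is linear in $(v_0,\omega')$ and $m_r^{\rm osc}$ is bilinear in $(v,\bar v)$.

Apply (E2) and (E3), at first order in $t$, to the data $(u_*+tv_0,\omega+t\omega')$. This gives a Floquet solution with exponent $\mu_J(t)$ of the form \eqref{mu}. Differentiating its equation and applying the same functional, we see that $\dot\mu_J=\pa_t\mu_J(0)$. Also $\dot m_r=\pa_tm_r(0)$. The derivatives of $m_r$ and $\fr_J$ are bounded by a fixed norm of $(v_0,\omega')$, uniformly in $J$. Therefore
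\[
\dot m_r=O(J),\qquad\dot\mu_J-\sum\nolimits_rJ^r\dot m_r=O(J).
\]

The remaining parts involve only packets. In \eqref{mr}, the first and second variations along $v$, $\bar v$ are $O(1)$ for $\sk$ and $l$, and $O(J^{1/2})$ for $q$. Their leading terms are of the kind described in Step 2, and non-zero harmonics have average $O(J^{-\infty})$. By Step 2 and \eqref{numbers}, after rescaling,
\[
\big(\omega_J^{\rm osc},\ J^{3/2}m^{\rm osc}_{3/2},\ Jm_1^{\rm osc},\ J^{1/2}m^{\rm osc}_{1/2}\big)
=\sqrt\kappa\,J^{3/2}\Big(\big(-\tfrac1{16},-\tfrac38,\tfrac12,-\tfrac14\big)+O_*\Big).
\]
The lemma follows, since $-\frac1{16}+\frac38-\frac12+\frac14=\frac1{16}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:add} completed]
Suppose that the new series $(\omega,\omega_J,m)$ satisfy a non-trivial linear relation. By \eqref{trans} at $a=0$, it involves $\omega_J$. So it can be written as
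\[
\omega_J-\sum\nolimits_rJ^rm_r=\bc\cdot(\omega,m),\qquad\bc\in\R^{\nu+3}.
\]
At $a=0$ the left hand side is $\fr_J(\lambda)$. By \eqref{trans}, $|\bc|\leq C$ uniformly in $J$. Now compare the coefficients of $a^2$. Lemma \ref{lem:self} gives $J^{3/2}\leq CJ$, which is false for large $J$.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}

\paragraph{The first generation.}
For Theorem \ref{thm:A}, we look for solutions of the form
\[
\big(j_0^{-1}\eta,\ \sqrt\kappa\,j_0^{-1/2}\psi\big)\big(\sqrt\kappa\,j_0^{3/2}t,\ j_0x\big).
\]
Then $(\eta,\psi)$ solves \eqref{ww} with surface tension $1$, gravity $g/(\kappa j_0^2)$, vorticity $\gamma/(\sqrt\kappa j_0^{3/2})$ and depth $j_0h$. For large $j_0$, Lemma \ref{lem:ND2} applies. For Theorem \ref{thm:B} we use Lemma \ref{lem:ND1}.

In both cases fix $s$, truncate the formal solution at an order larger than $3K$, and apply Theorem \ref{thm:NM} with $N_0=\rho^{-3}$, for small dyadic $\rho$. We take $\mathcal O=\{\rho/2\leq\ep\leq\rho\}$, where in the second case $(\kappa,\zeta)$ ranges over a fixed neighborhood of $(\kappa_*,\zeta_*)$. We obtain KAM families with
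\begin{equation}\label{gen0}
|\mathcal O\setminus\cC|\leq\rho^3,\qquad\|u-\ep u_\zeta^{\rm lin}\|_{C^s}+\max_{j\in S}|\omega_j-\Omega_j|=O(\ep^2).
\end{equation}
The Fourier support of $u$ contains the unit vectors, so it generates $\Z^S$. Countably many neighborhoods cover almost all $(\kappa,\zeta)$. Letting $s$ and $S$ vary as well, we get a countable collection of KAM families.

\paragraph{The next generations.}
Let $(w,\cC)$ be a KAM family whose Fourier supports generate $\Z^S$, and fix $s$. We truncate the series of Proposition \ref{prop:add} and apply Theorem \ref{thm:NM} with
\[
\mathcal O=\{|\lambda-\lambda_*|\leq\rho,\ \rho/2\leq a\leq\rho\},\qquad N_0=\rho^{-d-2}.
\]
The new Cantor set fills $\mathcal O$ up to a fraction $O(\rho)$. For small $\rho$, the new wave at $(\lambda,a)$ and its first $\nu$ frequencies are within $1/s$ of the old ones at $\lambda$, in $C^s(\T^{S'}\times\T)$. The surface tension is the same. The new Fourier support generates $\Z^{S'}$: finitely many old coefficients remain non-zero, and one coefficient with $\ell_J=-1$ has size $\rho$.

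Choose countably many of these families so as to maximize the measure of the set of those $\lambda$ over which one of them has a fiber of positive measure. This set has density one at almost every $\lambda_*\in\cC$. So it contains almost all of $\cC$. Doing this for every $s$ and every family, we obtain the next generation, and we continue indefinitely.

In each family we discard the null set of the points where $\omega$ is not Diophantine, or where, for some $s$, there is no fiber of positive measure. Then we discard, recursively, the points having a fiber which meets the set already discarded in positive measure. By Fubini's theorem, only a null set is removed in these countably many steps. The remaining waves have the following property:
\begin{itemize}
\item[$(*)$] each of them is approximated, in any $C^s$ norm and together with its frequencies, by remaining waves with one more site and the same physical parameters.
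\end{itemize}
They are linearly stable traveling waves in the sense of Definition \ref{def:TW}.

\paragraph{Infinitely many frequencies.}
Start from a remaining wave. By $(*)$ we can choose waves $u_i$, with sites $S_i$ and frequencies $\omega^i$, such that
\[
\|u_{i+1}-u_i\|_{C^{s+i}}+\max_{j\in S_i}|\omega_j^{i+1}-\omega_j^i|\leq\epsilon_i.
\]
At stage $i$ we record finitely many strict inequalities. They say that $\omega^i\cdot\ell\neq0$ for all $\ell\in\Z^{S_i}$ with $0<|\ell|\leq i$, and that certain Fourier coefficients, whose indices generate $\Z^{S_i}$, are not zero. We take the $\epsilon_i$ summable and so small that all these inequalities persist in the limit.

Let $S_\infty:=\bigcup S_i$. The $u_i$ converge in $C^0(\T^{S_\infty},C^{s'}(\T))$ for every $s'$, and each $\omega_j^i$ converges. So $u_i(\omega^it,\cdot)$ converges in $C^\infty(\T)$, locally uniformly in $t$, and the limit solves \eqref{ww}. By the recorded inequalities, it is a traveling wave with infinitely many frequencies. It is as close as we wish to the wave we started from. This proves Theorem \ref{thm:A}.

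\paragraph{Conclusion of the proof of Theorem \ref{thm:B}.}
By \eqref{gen0} and the Borel--Cantelli lemma, for almost every $(\kappa,\zeta)$ the values of $\ep$ which give a remaining wave have density one at $0$. So, for almost every $\kappa$, this holds for all $S$, all $s$ and a dense set of $\zeta$. Choose finitely many such $\zeta$ which approximate all the directions $a/|a|$ closely enough, and choose $\ep=|a|(1+o(1))$. Then every sufficiently small $a$ has a remaining wave with $\|u-u_a^{\rm lin}\|_{C^s}\leq|a|/s$ and $|\omega_j-\Omega_j|\leq1/s$ for $j\in S$. Letting $s\to\infty$ slowly as $a\to0$ gives the case $\nu=|S|$. The other cases follow from $(*)$ and from the previous paragraph. \qed

\section{Proof of Theorem \ref{thm:NM}}\label{sec:proofNM}

One step of the iteration passes from a scale $N$ to a fixed, possibly very large, power of $N$. This is affordable because we use the same approximate inverse many times: each use improves the accuracy and leaves the scale unchanged.

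Fix a ball $\mathcal V$ around $w_*$, in some norm $C^{s_0}$ with $s_0\geq5$, such that the ball of twice the radius consists of states with $V^{-1}$ uniformly bounded. Let $\tau$ be as in \eqref{mel}. We denote by $\cG+\rho$ the $\rho$-neighborhood of a set $\cG$.

\begin{lem}\label{lem:step}{\bf (Iterative step)}
There are $\mathtt b\geq2$ and $K_0$, depending only on $\mathcal V$, $d$ and $\tau$, such that the following holds for all $K\geq K_0$, all constants $(C_\alpha)$, and all $N$ large in terms of these. Let $w$ take values in $\mathcal V$, with $\|\pa^\alpha w\|\leq C_\alpha N^{|\alpha|}$ for all $\alpha$. Suppose that
\begin{gather}
|\mu\cdot n|\geq(N+\|n\|)^{-\tau}\quad\text{on }\cG,\text{ for all divisors},\label{melN}\\
|F|\leq N^{-K},\qquad|P^{-1}|\leq N\quad\text{on }\cG+N^{-1}.\notag
\end{gather}
Put $N_+:=N^{\mathtt b}$. Then there is an increment $\hat w$, whose Fourier transform in $(\vf,\lambda)$ is supported in the ball of radius $N_+$, such that $\sup\|\hat w\|\leq N^{-K/3}$ and $w+\hat w$ satisfies
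\[
|F|\leq N_+^{-K-1},\qquad|P^{-1}|\leq N_+\quad\text{on }\cG+N_+^{-1}.
\]
\end{lem}

\begin{proof}
In this proof the exponents $c$ do not depend on $K$, whereas the constants $C$ may. The number $K_0$ is chosen at the end, much larger than all the exponents. We call an object {\it small} if it is $N^{-K/2}$ times a moderate one, on a set $\cG+N^{-c}$.

By the interpolation inequality $\|f\|_{C^k}\leq C\|f\|_{C^0}^{1/2}\|f\|_{C^{2k}}^{1/2}$, rescaled to balls of radius $1/(2N)$, the error $F$ is small. By \eqref{BP}, the restriction of $B$ to $\E^-$ is small. We remove it from $Z$, and $F$ remains small.

{\sc Step 1: the torus.} Let $M\leq M_1\leq M_2$ be powers of $N$. We write $f=O_\sharp(\rho)$ if
\[
\|\pa_\vf^\alpha\pa_\lambda^{\alpha'}f\|_{H^s_M}\leq C\rho\,M_1^{|\alpha|}M_2^{|\alpha'|}\quad\text{on }\cG+M_2^{-1},\quad\text{for all }s,\alpha,\alpha'.
\]
Choose $M=N^c$, and then $M_1=M^c$, with $c$ large. Then $F_1=O_\sharp(N^{c-K/2})$. Moreover the finitely many tempered operators which occur in (E1) and \eqref{conj} map $O_\sharp(\rho)$ to $O_\sharp(N^c\rho)$.

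Let $L:=NM_1$. The part of a function $O_\sharp(\rho)$ with $|\ell(n)|>L$ is $O_\sharp(\rho N^{-i})$ for every $i$. Finally choose $M_2=N^cL^{\tau+2}$. By \eqref{melN} and \eqref{large}, on $\cG+M_2^{-1}$ the divisors with $|\ell(n)|\leq L$ satisfy
\begin{equation}\label{divb}
|\pa_\lambda^\alpha(\mu\cdot n)^{-1}|\leq C\|n\|^{-1}L^{\tau+1}M_2^{|\alpha|}.
\end{equation}

Let $T$ be the operator (E1), with $\cN^{-1}$ restricted to $|\ell(n)|\leq L$, and put $z:=(u,\omega)$. By \eqref{conj} and \eqref{divb}, if $f=O_\sharp(\rho)$ then
\[
Tf=O_\sharp(N^c\rho),\qquad\di F_1(z)Tf-f=O_\sharp(N^{c-K/2}\rho).
\]
On traveling functions, derivatives in $x$ are derivatives in $\vf$. So Lemma \ref{lem:DN} and the chain rule give, for $\hat z=O_\sharp(\rho)$ and $\hat z'=O_\sharp(\rho')$ with $\rho'\leq\rho\leq N^{-c}$,
\[
F_1(z+\hat z+\hat z')-F_1(z+\hat z)-\di F_1(z)\hat z'=O_\sharp(N^c\rho\rho').
\]
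Define $z_0:=z$ and $z_{i+1}:=z_i-TF_1(z_i)$, always with the same $T$. By induction,
\[
z_i-z=O_\sharp(N^{c-K/2}),\qquad F_1(z_i)=O_\sharp(N^{-(i+1)K/3}).
\]
After finitely many iterations, $F_1$ is smaller than any prescribed negative power of $N$. The increment is small, with exponents which do not depend on the number of iterations.

{\sc Step 2: the phases.} By Remark \ref{rem:lip}, $F_2$, $F_3$ and the restriction of $B$ to $\E^-$ are still small. The numbers $\mu\cdot n$ have changed by at most $CN^{c-K/2}\|n\|$. Choose new powers $M_1$, $L=NM_1$ and $M_2$, adapted to the new exponents. If $K_0$ is large, \eqref{divb} holds again. Apply (E2) to the harmonics $|\ell|\leq L$. The increment of $p$ is small, and the new $F_2$ is $O(N^{-i})$ for every $i$.

{\sc Step 3: reducibility.} Remove again from $Z$ the restriction of $B$ to $\E^-$. Then $Q=V^{-1}F_3$ is small. Choose $M_1$, $L$ and $M_2$ a third time, and define $O_\sharp$ with the norm of $\fK$ or of $\fK_1$. By \eqref{inv} and \eqref{divb}, the inverse of $[\cN,\cdot\,]$, restricted to $|\ell(n)|\leq L$, maps $O_\sharp(\rho)$ in $\fK$ to $O_\sharp(N^c\rho)$ in $\fK_1$. Each Picard iteration in (E3) thus gains a factor $N^{-K/3}$. After finitely many of them, $F_3$ is smaller than any prescribed negative power of $N$. The increments of $V$ and $Z$ are small.

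{\sc Step 4: smoothing.} Multiply the total increment by a moderate cut-off in $\lambda$, equal to $1$ on a set $\cG+N^{-c}$. The product $f$ is defined for all $\lambda$, and $\|\pa^\alpha f\|\leq CN^{-K/2}N^{c(1+|\alpha|)}$. Take $\mathtt b:=c+2$. Let $\hat w$ be obtained from $f$ by a smooth, even Fourier cut-off in $(\vf,\lambda)$ at the radius $N_+$. Then $\hat w-f$ is $O(N^{-i})$ in each $C^k$ norm, for every $i$. By Remark \ref{rem:lip} the same holds for the resulting change of $F$. Finally, the total change of $P$ is small. We prescribe the accuracy $N_+^{-K-2}$ in Steps 1 and 3, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NM}]
Let $N_{i+1}:=N_i^{\mathtt b}$ and $\cG_{-1}:=\mathcal O$. Given $w_i$, let $\cG_i$ be the subset of $\cG_{i-1}$ where \eqref{melN} holds for $w_i$ and $N_i$. Let $w_{i+1}:=w_i+\hat w_i$ be given by Lemma \ref{lem:step}, with an exponent $K^{(i)}\geq K$. By Bernstein's inequality,
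\[
\|\hat w_i\|_{C^k}\leq C_kN_i^{\mathtt bk-K^{(i)}/3}.
\]
Hence $\|\pa^\alpha w_i\|\leq C_\alpha N_i^{|\alpha|}$, with constants independent of $i$. Choose $K$ large in terms of $K_0$, $\mathtt b$, $s_0$, $s$ and $k_0$. Then the $w_i$ stay in $\mathcal V$, and within $N_0^{-1}$ of $w_0$ in $C^s$. By Remark \ref{rem:lip}, they also satisfy \eqref{trans} and \eqref{trans2} with uniform constants.

We start with $K^{(0)}=K$. We increase the exponent by one whenever $N_{i+1}$ exceeds the threshold which Lemma \ref{lem:step} requires for the increased value. Then $K^{(i)}\to\infty$, so that $w_i$ converges in $C^\infty$ to a family $w$. On $\cC:=\bigcap\cG_i$ we have $F(w)=0$. There $P$ is invertible, because its total change is $o(N_0^{-1})$. Finally, by \eqref{meas} and the count of the divisors,
\[
|\mathcal O\setminus\cC|\leq C\sum_{i\geq0}\sum_n(N_i+\|n\|)^{-\nu-7}\leq C\sum_{i\geq0}N_i^{-3}\leq N_0^{-1}.\qedhere
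\]
\end{proof}

\end{document}
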